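\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
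\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}

\title{On lifting isogenies with their elementary divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$. We show that an isogeny of principally polarized Abelian varieties over $k$ that respects the polarizations up to a scalar lifts to every ramified extension of $W(k)$, for example to $W(k)[\sqrt{p}]$, without changing the elementary divisors of its kernel. Hence all strata of the moduli space of such isogenies are flat over $\Zp$.

For a Shimura variety of Hodge type at an odd hyperspecial prime we show that a quasi-isogeny of type $\lambda$ admits such a lift if and only if $\lambda$ is fixed by Frobenius. We also show that the analogous statement at Iwahori level is false for $\GL_4$.
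\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the reduction modulo $p$ of Hecke correspondences at $p$. In characteristic $0$ such a correspondence parametrizes isogenies of a fixed type. The type of an isogeny also makes sense in characteristic $p$, and we want to know whether the two notions fit together.

Let us explain this in the Siegel case. Fix $g \geq 1$, a power $N$ of $p$ and a sufficiently small level away from $p$. Let $\cI$ be the moduli space over $\Zp$ of isogenies
\[
    f \colon (A,\theta) \to (A',\theta'), \qquad f^*\theta' = N\theta,
\]
between principally polarized Abelian varieties of dimension $g$ with level structure. The \emph{type} of a geometric point of $\cI$ is the partition $\lambda = (\lambda_1 \geq \dots \geq \lambda_{2g})$ for which $\ker(f)[p^i]$ has order $\prod_j p^{\min(i,\lambda_j)}$ for all $i$. The numbers $p^{\lambda_j}$ are the elementary divisors of $f$ on Tate modules in characteristic $0$, and on Dieudonn\'e modules in characteristic $p$. The order of $\ker(f)[p^i]$ is upper semicontinuous, so we obtain a decomposition
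\[
    \cI = \bigsqcup_\lambda \cI_\lambda
\]
into reduced locally closed subschemes. The generic fiber of $\cI_\lambda$ is the Hecke correspondence attached to $\lambda$.

It is known that every point of $\cI$ lifts to characteristic $0$. The classical argument first deforms the isogeny to an ordinary one. This allows the type to increase, and it does not bound the ramification of the ring over which the lift is defined. So the following question remains.

\begin{question}
Does every isogeny in characteristic $p$ lift to an isogeny of the same type in characteristic $0$? If so, how much ramification is needed?
\end{question}

We answer both parts, for Siegel varieties and for Shimura varieties of Hodge type at odd primes of hyperspecial level.

\medskip

The closest earlier results are the following.

\begin{itemize}
\item Oort and Mumford (\cite{OM}) show that every finite commutative group scheme lifts to characteristic $0$. Norman and Oort (\cite{NO}) prove the same for polarized Abelian varieties, and Norman (\cite{Norman}) shows that ramification index $2$ suffices for these when $p$ is odd.

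\item De Jong (\cite{dJ}) stratifies the moduli space of polarized Abelian varieties by the elementary divisors of the polarization on the Dieudonn\'e module. The decomposition of $\cI$ above is the analog for isogenies.

\item If $\lambda$ is minuscule, the Hecke correspondence is a Shimura variety of parahoric level. For the general linear and symplectic groups the first part of the question then follows from the flatness of local models, due to G\"ortz (\cite{Go1}, \cite{Go2}).

\item The spaces $\cI$ are studied by Faltings and Chai (\cite[Chapter VII]{FC}). Wedhorn (\cite{We}) proves that their ordinary locus is dense, in PEL situations where the group is split at $p$. For non-split groups this density can fail (\cite{BW}). Xiao and Zhu (\cite{XZ}) study the perfect special fibers of spaces of isogenies of bounded type for all unramified groups.

\item Lee and Madapusi have announced a construction of integral spaces of isogenies of bounded type by means of the Vinberg monoid. I have not been able to consult this work. A flatness theorem for those spaces would overlap with Corollary~\ref{cor:flat} below, but would not by itself bound the ramification.
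\end{itemize}

\subsection*{Content}
Let $k$ be a perfect field of characteristic $p$, and let $\cO$ be the ring of integers of a totally ramified extension of $W(k)[1/p]$ of finite degree $e$.

\subsubsection*{Abelian varieties}
Our first result holds for all primes, including $p=2$.

\begin{introtheorem}[Theorem~\ref{thm:siegel}]
Suppose that $e \geq 2$. Let $f \colon (A,\theta) \to (A',\theta')$ be an isogeny of principally polarized Abelian varieties over $k$ with $f^*\theta' = N\theta$ for some $N \geq 1$. Then $(A,\theta)$, $(A',\theta')$ and $f$ lift to $\cO$ in such a way that the lift $\tilde f$ has $\ker(\tilde f)[n]$ flat over $\cO$ for every $n \geq 1$.
\end{introtheorem}

Thus the single ring $W(k)[\sqrt p]$ works for all dimensions and all degrees, and every $\cI_\lambda$ is flat over $\Zp$. The condition $e \geq 2$ cannot be dropped.

\subsubsection*{Shimura varieties of Hodge type}
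For a general Shimura variety the type of a quasi-isogeny is a dominant cocharacter $\lambda$. In characteristic $0$ only cocharacters that are fixed by the Frobenius $\sigma$ occur, while in characteristic $p$ there can be others. This turns out to be the only obstruction.

\begin{introtheorem}[Theorem~\ref{thm:hodge}]
Let $p>2$, $k = \overline{\mathbb F}_p$ and $e \geq 2$. Let $f$ be a quasi-isogeny of type $\lambda$ between two $k$-points of a Shimura variety of Hodge type with hyperspecial level at $p$. Then $f$ lifts to a quasi-isogeny of type $\lambda$ between two $\cO$-points if and only if $\sigma\lambda = \lambda$. If $\sigma\lambda \neq \lambda$ and $e<p-1$, then $f$ does not lift to $\cO$ at all.
\end{introtheorem}

The underlying local statement (Theorem~\ref{thm:local}) holds for every unramified group, every minuscule cocharacter and every $p$. We do not decide whether a quasi-isogeny with $\sigma\lambda \neq \lambda$ lifts, with a larger type, when $e \geq p-1$.

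\subsubsection*{Iwahori level}
The hypothesis on the level matters.

\begin{introtheorem}[Theorem~\ref{thm:iwahori}]
There is a quasi-isogeny between $p$-divisible groups of height $4$ with Iwahori level structure that has no lift to characteristic $0$ with the same relative position.
\end{introtheorem}

\subsubsection*{The method}
A Dieudonn\'e module with $G$-structure is a twisted conjugacy class of matrices. To lift it, it is enough to lift the double coset that contains it. This is the principle behind local models; for displays with parahoric structure see Pappas (\cite{Pa}) and Hoff (\cite{Ho}). We apply it to the common stabilizer of two lattices in relative position $\lambda$, which is in general not parahoric. Only finitely many double cosets for this group come from isogenies, and each is represented by a translation times a product of commuting reflections (Proposition~\ref{prop:normal}). This reduces the problem to one identity between $2 \times 2$ matrices (Proposition~\ref{prop:deform}).

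\subsection*{Notation}
\begin{itemize}
\item We write $W = W(k)$ and $L = W[1/p]$, with Frobenius $\sigma$. We set $\fS = W[[u]]$ and extend $\sigma$ to $\varphi \colon \fS \to \fS$ by $\varphi(u) = u^p$.

\item $G$ is a reductive group scheme over $\Zp$ with connected fibers, and $T$ is a maximal torus of a Borel subgroup of $G$. We assume that $T_W$ is split. This holds if $G$ is split or if $k$ is algebraically closed.

\item $X_*$, $\Phi$ and $W_0$ are the cocharacter lattice, the set of roots and the Weyl group of $(G_W,T_W)$. The Frobenius acts on $X_*$ and preserves the dominant cocharacters. We call $a \in X_*$ \emph{minuscule} if $|\langle \alpha,a\rangle| \leq 1$ for all $\alpha \in \Phi$. We fix a minuscule $\mu \in X_*$.

\item For $\alpha \in \Phi$ we fix a homomorphism $i_\alpha \colon \SL_{2,W} \to G_W$ that restricts to $\alpha^\vee$ on the diagonal torus and to a parametrization $x_\alpha$ of the root group on the upper unipotent matrices. For $\nu \in X_*$ and $m = \langle \alpha,\nu\rangle$ we then have
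\begin{equation}\label{eq:conj}
    \nu(t)\, i_\alpha \mat{z_1}{z_2}{z_3}{z_4} \nu(t)^{-1} = i_\alpha \mat{z_1}{t^m z_2}{t^{-m}z_3}{z_4}.
\end{equation}
We put $n_\alpha = i_\alpha\left(\begin{smallmatrix} 0&1\\-1&0\end{smallmatrix}\right)$. It represents the reflection $s_\alpha$.

\item We write $K = G(W)$, and for $\nu \in X_*$ we write $p^\nu = \nu(p)$ and $K_\nu = p^\nu K p^{-\nu}$. Thus $x_\alpha(z) \in K_\nu$ if $v_p(z) \geq \langle\alpha,\nu\rangle$. By the Cartan decomposition every $\gamma \in G(L)$ lies in $Kp^\lambda K$ for a unique dominant $\lambda$, called the \emph{type} of $\gamma$.
\end{itemize}

\section{Double cosets}

In this section we fix $\lambda \in X_*$ and study the set
\[
    Z_\lambda = \{\, b \in Kp^\mu K \mid p^{-\lambda} b\, p^\lambda \in Kp^\mu K \,\}.
\]
It is stable under left and right multiplication by $K \cap K_\lambda$. The Frobenius plays no role here.

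\subsection{Minuscule cocharacters}

\begin{lemma}\label{lem:chamber}
Let $\nu, a \in X_*$ with $a$ minuscule. Then there is a system of positive roots for which both $\nu$ and $\nu + a$ are dominant.
\end{lemma}

\begin{proof}
Choose a positive system for which $\nu + \frac12 a$ is dominant, and let $\alpha$ be a positive root. Then either $\langle\alpha,\nu\rangle \geq 1$, or $\langle\alpha,\nu\rangle = 0$ and $\langle\alpha,a\rangle \geq 0$. In both cases $\alpha$ is nonnegative on $\nu$ and on $\nu+a$.
\end{proof}

The use of orthogonal roots in the next lemma goes back to Richardson, R\"ohrle and Steinberg (\cite{RRS}).

\begin{lemma}\label{lem:roots}
Let $\nu,a,c \in X_*$ with $a$ and $c$ minuscule, and suppose that $\nu + c \in W_0(\nu+a)$. Then there are pairwise orthogonal roots $\beta_1,\dots,\beta_r$, with $r \geq 0$, such that
\[
    \langle\beta_i,\nu\rangle = 0, \qquad \langle\beta_i,a\rangle = 1, \qquad c = a - \sum_{i=1}^r \beta_i^\vee .
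\]
\end{lemma}

\begin{proof}
Let $\Phi_\nu$ be the set of roots that vanish on $\nu$, and let $W_\nu$ be its Weyl group. Choose a positive system for which $\nu$ is dominant. Let $a^+ \in W_\nu a$ and $c^+ \in W_\nu c$ be the elements that are dominant for $\Phi_\nu$. As $a^+$ and $c^+$ are minuscule, $\nu + a^+$ and $\nu+c^+$ are dominant for $\Phi$. They are conjugate under $W_0$, hence equal. Thus $c \in W_\nu a$.

We now prove the conclusion for all minuscule $a \in W_\nu c$, by induction on $|a-c|$ for a $W_0$-invariant Euclidean norm. Suppose $a \neq c$. Then some $\beta \in \Phi_\nu$ satisfies $\langle\beta,a\rangle = 1$ and $\langle\beta,c\rangle = -1$. Indeed, otherwise a closed chamber for $\Phi_\nu$ containing $a+c$ would contain both $a$ and $c$, which forces $a=c$.

Put $a_1 = s_\beta a = a - \beta^\vee$. Since $\langle \beta, a-c\rangle = 2$, we have $|a_1-c|^2 = |a-c|^2 - |\beta^\vee|^2$. By induction $c = a_1 - \sum_{i \geq 2}\beta_i^\vee$ for pairwise orthogonal $\beta_i \in \Phi_\nu$ with $\langle\beta_i,a_1\rangle = 1$. In particular $\langle\beta_i,c\rangle = -1$. As $a$ and $s_\beta c = c+\beta^\vee$ are minuscule, we get
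\[
    1 + \langle\beta_i,\beta^\vee\rangle = \langle\beta_i,a\rangle \leq 1
    \quad\text{and}\quad
    -1 + \langle\beta_i,\beta^\vee\rangle = \langle\beta_i,s_\beta c\rangle \geq -1 .
\]
So $\langle\beta_i,\beta^\vee\rangle = 0$ and $\langle\beta_i,a\rangle = 1$, and we can take $\beta_1 = \beta$.
\end{proof}

\begin{remark}\label{rmk:commute}
Let $\beta$ and $\beta'$ be orthogonal roots that take the value $1$ on a minuscule cocharacter $a$. For integers $m,m' \geq 1$ the character $m\beta + m'\beta'$ is not a root, because its value on $a$ is at least $2$. Applying $s_\beta$ and $s_{\beta'}$ shows that $\pm m\beta \pm m'\beta'$ is not a root either. By the Chevalley relations the images of $i_\beta$ and $i_{\beta'}$ therefore commute.
\end{remark}

\begin{lemma}\label{lem:bruhat}
Let $U \subseteq G_W$ be the unipotent subgroup attached to any system of positive roots. Then $Kp^\mu K = \bigcup_{a \in W_0\mu} U(W)\,p^a K$.
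\end{lemma}

\begin{proof}
Let $P \supseteq T_W$ be the parabolic subgroup whose roots are the $\alpha$ with $\langle\alpha,\mu\rangle \leq 0$, so that $P(W) \subseteq K_\mu$. The kernel of $K \to G(k)$ is generated by elements of $T(W)$ and the groups $x_\alpha(pW)$. It lies in $K_\mu$ because $\mu$ is minuscule. Hence $K \cap K_\mu$ contains the preimage of $P(k)$. The Bruhat decomposition $G(k) = \bigcup_w U(k)\dot wP(k)$ now gives $K = \bigcup_w U(W)\dot w(K \cap K_\mu)$, and the claim follows.
\end{proof}

\subsection{A normal form}

\begin{proposition}\label{prop:normal}
Let $b \in Z_\lambda$. Then
\[
    b = k_1\, p^a\, n_{\beta_1} \cdots n_{\beta_r}\, k_2
\]
for some $k_1,k_2 \in K \cap K_\lambda$, some $a \in W_0\mu$ and pairwise orthogonal roots $\beta_1,\dots,\beta_r$ with $\langle\beta_i,a\rangle = \langle\beta_i,\lambda\rangle = 1$.
\end{proposition}

\begin{proof}
We may multiply $b$ on the left by elements of $K \cap K_\lambda$. First apply Lemma~\ref{lem:bruhat} to $b$ and to a positive system for which $-\lambda$ is dominant. For this system $U(W) \subseteq K \cap K_\lambda$. So we may assume that
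\begin{equation}\label{eq:first}
    bK = p^aK \quad \text{with } a \in W_0\mu .
\end{equation}

Put $\nu = \lambda - a$. By Lemma~\ref{lem:chamber} there is a second positive system for which both $\nu$ and $\lambda$ are dominant; let $U'$ be its unipotent subgroup. By Lemma~\ref{lem:bruhat} we have $p^{-\lambda}bp^\lambda \in y\,p^cK$ with $y \in U'(W)$ and $c \in W_0\mu$. The element $h = p^\lambda y p^{-\lambda}$ is a product of elements $x_\alpha(z)$, where $\alpha$ is positive for the second system and
\[
    v_p(z) \geq \langle\alpha,\lambda\rangle \geq \max\bigl(0,\langle\alpha,a\rangle\bigr).
\]
Hence $h \in K \cap K_\lambda \cap K_a$. Replacing $b$ by $h^{-1}b$ preserves \eqref{eq:first} and gives in addition
\begin{equation}\label{eq:second}
    b\,p^\lambda K = p^{\lambda+c}K .
\end{equation}

Since $p^{-a}b \in K$, it follows that $p^{\nu+c} \in Kp^\lambda K$. This means that $\nu + c \in W_0(\nu+a)$. Let $\beta_1,\dots,\beta_r$ be the roots given by Lemma~\ref{lem:roots}. They satisfy $\langle\beta_i,\lambda\rangle = \langle\beta_i,a\rangle = 1$, and so
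\[
    s_{\beta_1}\cdots s_{\beta_r}\lambda = \lambda - \sum_i\beta_i^\vee = \nu + c .
\]
Thus $b_0 = p^an_{\beta_1}\cdots n_{\beta_r}$ also satisfies \eqref{eq:first} and \eqref{eq:second}. Therefore $b_0^{-1}b \in K \cap K_\lambda$.
\end{proof}

\subsection{Deforming the normal form}

\begin{proposition}\label{prop:deform}
Let $v \in u\fS$ and $\xi = p+uv$. For every $b \in Z_\lambda$ there is an element $B \in G(\fS[1/\xi])$ with the following properties.
\begin{enumerate}
\item $B$ reduces to $b$ modulo $u$.
\item Both $B$ and $p^{-\lambda}Bp^\lambda$ lie in the subset $G(\fS)\mu(\xi)G(\fS)$ of $G(\fS[1/p\xi])$.
\item For every character $\chi$ of $G_W$ we have $\chi(B) \in W^\times\cdot\xi^{\langle\chi,\mu\rangle}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $B$ works for $b$ and $k_1,k_2 \in K \cap K_\lambda$, then $k_1Bk_2$ works for $k_1bk_2$. By Proposition~\ref{prop:normal} we may therefore assume that $b = p^an_{\beta_1}\cdots n_{\beta_r}$, with $a$ and the $\beta_i$ as described there. By Remark~\ref{rmk:commute} the product $j = \prod_i i_{\beta_i}$ is a homomorphism $\SL_{2,W} \to G_W$. Formula \eqref{eq:conj} holds for $j$ with $m=1$, both for $\nu = a$ and for $\nu = \lambda$. Define
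\[
    B = j\mat{1}{-u}{0}{1}\cdot a(\xi)\cdot j\mat{0}{1}{-1}{v}.
\]
This element lies in $G(\fS)\mu(\xi)G(\fS)$ and satisfies (3). It satisfies (1) because $v \equiv 0$ modulo $u$.

Moving $a(\xi)$ to the left and using $\xi - uv = p$, we find
\[
    B = a(\xi)\, j\mat{u/\xi}{p/\xi}{-1}{v},
    \qquad\text{hence}\qquad
    p^{-\lambda}Bp^\lambda = a(\xi)\, j\mat{u/\xi}{1/\xi}{-p}{v}.
\]
Now we use the identity
\[
    \mat{u/\xi}{1/\xi}{-p}{v} = \mat{1}{0}{\xi v}{1}\mat{\xi^{-1}}{0}{0}{\xi}\mat{u}{1}{-1}{0}.
\]
With $c = a - \sum_i\beta_i^\vee = s_{\beta_1}\cdots s_{\beta_r}a \in W_0\mu$ it gives
\[
    p^{-\lambda}Bp^\lambda = j\mat{1}{0}{v}{1}\cdot c(\xi)\cdot j\mat{u}{1}{-1}{0} \in G(\fS)\mu(\xi)G(\fS). \qedhere
\]
\end{proof}

\section{Lifting isogenies}

We now read Proposition~\ref{prop:deform} as a statement about Breuil--Kisin modules, and then pass to Abelian varieties and Shimura varieties.

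\begin{notation}
Let $\cO$ be the ring of integers of a totally ramified extension of $L$ of finite degree $e$, with uniformizer $\pi$. Let $\xi$ be a generator of the kernel of $\fS \to \cO$, $u \mapsto \pi$, with $\xi(0) = p$.

If $e \geq 2$, we take $\xi = p+uv$, where $v \in u\fS$ is a lift of $-p/\pi \in \pi\cO$. This is a generator of the kernel, because $\fS/\xi$ is a discrete valuation ring that surjects onto $\cO$.

Let $C$ be an algebraic closure of $k((u))$. We view $W(C)$ as an $\fS$-algebra via $u \mapsto [u]$. This map is compatible with Frobenius and sends $\xi$ to a unit.
\end{notation}

\subsection{Breuil--Kisin modules with $G$-structure}

\begin{definition}
A \emph{quasi-isogeny over $k$} is a triple $(b,b',\gamma)$ with
\[
    b,b' \in Kp^\mu K, \qquad \gamma \in G(L), \qquad \gamma b' = b\,\sigma(\gamma).
\]
Its \emph{type} is the type of $\gamma$. A \emph{lift} of $(b,b',\gamma)$ to $\cO$ is a triple $(B,B',\Gamma)$ that reduces to it modulo $u$ and satisfies
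\[
    B,B' \in G(\fS)\mu(\xi)G(\fS), \qquad \Gamma \in G(\fS[1/p]), \qquad \Gamma B' = B\,\varphi(\Gamma).
\]
The \emph{generic type} of the lift is the type of $\Gamma$ as an element of $G(W(C)[1/p])$.
\end{definition}

\begin{theorem}\label{thm:local}
Let $e \geq 2$ and let $(b,b',\gamma)$ be a quasi-isogeny of type $\lambda$ over $k$. It has a lift to $\cO$ of generic type $\lambda$ if and only if $\sigma\lambda = \lambda$.

In this case there is a lift with $\Gamma = \gamma$ such that $\chi(B)$ and $\chi(B')$ lie in $W^\times\cdot\xi^{\langle\chi,\mu\rangle}$ for every character $\chi$ of $G_W$.
\end{theorem}

\begin{proof}
Let $(B,B',\Gamma)$ be a lift. The elements $B$ and $B'$ lie in $G(W(C))$. By Lang's theorem there are $Y,Y' \in G(W(C))$ with $B\varphi(Y) = Y$ and $B'\varphi(Y') = Y'$. Then $Y^{-1}\Gamma Y'$ is fixed by $\varphi$, so it lies in $G(\Qp)$. Its type is the generic type of the lift, which is therefore fixed by $\sigma$.

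Conversely, suppose that $\sigma\lambda = \lambda$, so that $\sigma(p^\lambda) = p^\lambda$. Write $\gamma = hp^\lambda h'$ with $h,h' \in K$, and put $b_1 = h^{-1}b\,\sigma(h)$. Then
\[
    p^{-\lambda}b_1p^\lambda = h'\,b'\,\sigma(h')^{-1},
\]
so $b_1 \in Z_\lambda$. Let $B_1$ be the element attached to $b_1$ by Proposition~\ref{prop:deform}, and set
\[
    B = h\,B_1\,\sigma(h)^{-1}, \qquad B' = h'^{-1}\,(p^{-\lambda}B_1p^\lambda)\,\sigma(h').
\]
Then $\gamma B' = B\sigma(\gamma)$, and $(B,B',\gamma)$ is a lift with the required properties.
\end{proof}

\begin{example}
The condition $\sigma\lambda=\lambda$ is not automatic. Let $G$ be the restriction of scalars of $\GL_2$ from $W(\mathbb F_{p^2})$ to $\Zp$. Then $\sigma$ exchanges the two factors of $X_* = \mathbb Z^2 \times \mathbb Z^2$. Take
\[
    \mu = \bigl((1,0),(0,1)\bigr), \qquad c = \bigl((0,1),(1,0)\bigr), \qquad \lambda = \bigl((1,-1),(0,0)\bigr).
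\]
We have $c \in W_0\mu$ and $\lambda + c = \mu + \sigma\lambda$. So $(p^\mu,p^c,p^\lambda)$ is a quasi-isogeny of type $\lambda \neq \sigma\lambda$.
\end{example}

\subsection{Application to Abelian varieties}

For a $p$-divisible group or a finite commutative $p$-group scheme $X$ over $k$ we write $D(X)$ for its contravariant Dieudonn\'e module. We normalize it so that $\sigma^*D(X)$ is the crystalline Dieudonn\'e module. We use the following classification.

\begin{theorem}[Kisin, Kim, Lau, Liu]\label{thm:bk}
There is an anti-equivalence $X \mapsto \fM(X)$ from $p$-divisible groups over $\cO$ to finite free $\fS$-modules $\fM$ with a $\varphi$-linear endomorphism $F$ whose linearization has cokernel killed by $\xi$. It has the following properties.
\begin{enumerate}
\item There is a natural isomorphism $\fM(X)/u\fM(X) \cong D(X_k)$ compatible with $F$.
\item There is a natural isomorphism $\fM(X) \otimes_\fS W(C) \cong \Hom(T_pX,W(C))$ compatible with Frobenius.
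\item There is a natural perfect pairing $\fM(X) \times \fM(X^\vee) \to \fS$ that satisfies $\langle Fx,Fy\rangle = \xi\varphi\langle x,y\rangle$ and reduces to the duality pairing of Dieudonn\'e modules.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{Ki06} for $p>2$ and \cite{Kim}, \cite{Lau}, \cite{Liu} for $p=2$. The compatibilities are collected in \cite[Section 2]{KMP}. The choice of $\xi$ with $\xi(0)=p$ does not matter in (3), since every element of $1+u\fS$ has the form $\varphi(\eta)/\eta$ with $\eta \in 1+u\fS$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\tilde f \colon X \to X'$ be an isogeny of $p$-divisible groups over $\cO$. Suppose that in suitable bases $\fM(\tilde f)$ is given by a matrix $\gamma$ with entries in $W$. Then $\ker(\tilde f)[p^i]$ is flat over $\cO$ for all $i$.
\end{lemma}

\begin{proof}
Let $p^{\lambda_j}$ be the elementary divisors of $\gamma$. By Theorem~\ref{thm:bk}(1) the special fiber of $\ker(\tilde f)$ has Dieudonn\'e module $\bigoplus_j W/p^{\lambda_j}$. By Theorem~\ref{thm:bk}(2) its geometric generic fiber is $\bigoplus_j \mathbb Z/p^{\lambda_j}$. Hence both fibers of the finite $\cO$-scheme $\ker(\tilde f)[p^i]$ have order $\prod_j p^{\min(i,\lambda_j)}$, and so it is flat.
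\end{proof}

\begin{theorem}\label{thm:siegel}
Let $e \geq 2$. Let $f \colon (A,\theta) \to (A',\theta')$ be an isogeny of principally polarized Abelian varieties over $k$ with $f^*\theta' = N\theta$ for some $N \geq 1$. Then there is a lift
\[
    \tilde f \colon (\tilde A,\tilde\theta) \to (\tilde A',\tilde\theta'), \qquad \tilde f^*\tilde\theta' = N\tilde\theta,
\]
to principally polarized Abelian schemes over $\cO$ such that $\ker(\tilde f)[n]$ is flat over $\cO$ for all $n \geq 1$.
\end{theorem}

\begin{proof}
Let $g = \dim A$, $G = \GSp_{2g}$ and $\mu = (1^{(g)},0^{(g)})$. The polarizations give perfect alternating forms on $D(A[p^\infty])$ and $D(A'[p^\infty])$ with $\langle Fx,Fy\rangle = p\,\sigma\langle x,y\rangle$. Choose symplectic bases. The two Frobenius operators are then $b\sigma$ and $b'\sigma$ for integral symplectic similitudes $b$ and $b'$ with multiplier $p$. In particular $b,b' \in Kp^\mu K$. The map $D(f)$ is given by an integral matrix $\gamma \in G(L)$ with $\gamma b' = b\sigma(\gamma)$.

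As $G$ is split, $\sigma$ acts trivially on $X_*$. So Theorem~\ref{thm:local} gives a lift $(B,B',\gamma)$. The multipliers of $B$ and $B'$ lie in $W^\times\xi$ and reduce to $p$ modulo $u$, so they are equal to $\xi$.

By Theorem~\ref{thm:bk} the modules $(\fS^{2g},B\varphi)$ and $(\fS^{2g},B'\varphi)$ define lifts $X$ and $X'$ of $A[p^\infty]$ and $A'[p^\infty]$. The matrix $\gamma$ defines a lift $X \to X'$ of $f[p^\infty]$. The standard symplectic form on $\fS^{2g}$ defines isomorphisms $X \to X^\vee$ and $X' \to X'^\vee$ that lift $\theta[p^\infty]$ and $\theta'[p^\infty]$.

The Serre--Tate theorem now gives compatible lifts of $A$, $A'$, $f$, $\theta$ and $\theta'$ to all the rings $\cO/\pi^m$. Homomorphisms of Abelian schemes lift in at most one way. Hence the lifts of $\theta$ and $\theta'$ are symmetric, and the relation $f^*\theta' = N\theta$ persists. The pullbacks of the Poincar\'e bundles along the graphs of these lifts are ample on the special fiber. By Grothendieck's existence theorem all the data therefore algebraize over $\cO$, and $\tilde\theta$ and $\tilde\theta'$ are principal polarizations.

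The prime-to-$p$ part of $\ker(\tilde f)$ is \'etale, so the flatness assertion follows from Lemma~\ref{lem:flat}.
\end{proof}

\begin{remark}
The theorem is false for $e=1$. The Frobenius isogeny of a supersingular elliptic curve has kernel $\alpha_p$, which does not lift to $W$ by the classification of Tate and Oort (\cite{TO}).
\end{remark}

\begin{corollary}\label{cor:flat}
Every stratum $\cI_\lambda$ of the moduli space $\cI$ from the introduction is flat over $\Zp$. In particular it is a dense open subscheme of the closure in $\cI$ of the Hecke correspondence attached to $\lambda$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:siegel} to a geometric point of the special fiber of $\cI_\lambda$. The level structure lifts uniquely, and the generic point of the lift again has type $\lambda$. Hence the generic fiber of $\cI_\lambda$ is dense. As $\cI_\lambda$ is reduced, it is flat.
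\end{proof}

The group $\GL_h$ gives a refinement of the theorem of Oort and Mumford.

\begin{corollary}
A finite commutative group scheme $H$ over $k$ that is killed by $p^m$ lifts to a finite flat commutative group scheme in characteristic $0$ that is killed by $p^m$.
\end{corollary}

\begin{proof}
By Raynaud's embedding theorem (\cite[Th\'eor\`eme 3.1.1]{BBM}), $H$ is the kernel of an isogeny of $p$-divisible groups, say of height $h$ and dimension $d$. Apply Theorem~\ref{thm:local} with $G = \GL_h$ and $\mu = (1^{(d)},0^{(h-d)})$, and then Theorem~\ref{thm:bk}. This gives a lift $\tilde H$ of $H$. By Lemma~\ref{lem:flat} its subgroup $\tilde H[p^m]$ is flat. It has the same special fiber as $\tilde H$, so it equals $\tilde H$.
\end{proof}

\subsection{Application to Shimura varieties}

\begin{notation}
In this subsection $p>2$ and $k = \overline{\mathbb F}_p$. Let $\cS$ be Kisin's integral canonical model (\cite{Ki10}) of a Shimura variety of Hodge type with hyperspecial level $G(\Zp)$ at $p$ and sufficiently small level away from $p$, base changed to $W$. It carries an Abelian scheme $A$. The group $G$ is the stabilizer in $\GL(\Lambda)$ of a family of tensors $s_i \in \Lambda^\otimes$, where $\Lambda$ is the dual of the $\Zp$-lattice in the symplectic representation.

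For $x \in \cS(k)$ there are Frobenius-invariant tensors $s_{i,x}$ on $D(A_x[p^\infty])$ and an isomorphism
\[
    \bigl(D(A_x[p^\infty]),s_{i,x}\bigr) \cong (\Lambda_W,s_i).
\]
It identifies the Frobenius with $b_x\sigma$ for some $b_x \in Kp^\mu K$. Here $\mu$ does not depend on $x$ and has weights $0$ and $1$ on $\Lambda_W$. For $\tilde x \in \cS(\cO)$ there are likewise Galois-invariant tensors on the dual of $T_pA_{\tilde x}$, which make it isomorphic to $(\Lambda,s_i)$. See \cite[Sections 1.3 and 1.4]{Ki17}.
\end{notation}

\begin{definition}
A \emph{quasi-isogeny} from $x \in \cS(k)$ to $x' \in \cS(k)$ is a quasi-isogeny $A_x \to A_{x'}$ that respects the tensors on the rational Dieudonn\'e modules. It is given by an element of $G(L)$, whose type we call the \emph{type} of the quasi-isogeny. For points of $\cS(\cO)$ we make the same definition using the duals of the rational $p$-adic Tate modules.
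\end{definition}

One may also require compatibility with the polarizations and with the level structures away from $p$. These conditions are inherited by any lift, so they do not affect what follows.

\begin{lemma}[Kisin]\label{lem:kisin}
Let $x \in \cS(k)$.
\begin{enumerate}
\item If $B \in G(\fS)\mu(\xi)G(\fS)$ reduces to $b_x$, then the deformation of $A_x[p^\infty]$ attached to $(\Lambda_\fS,B\varphi)$ comes from a lift $\tilde x \in \cS(\cO)$ of $x$. Its \'etale tensors correspond to the $s_i$ under Theorem~\ref{thm:bk}(2).
\item For every lift $\tilde x \in \cS(\cO)$ of $x$ there is an isomorphism $\fM(A_{\tilde x}[p^\infty]) \cong \Lambda_\fS$ under which the $s_i$ induce both the \'etale tensors and the $s_{i,x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\fM$ is the restriction of a fully faithful tensor functor on lattices in crystalline representations, whose reduction modulo $u$ is compatible with the crystalline comparison isomorphism (\cite[Theorem 1.2.1]{Ki10}). Part (2) is \cite[Corollary 1.3.5]{Ki10}.

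For (1), let $X$ be the deformation. The $s_i$ are invariant under $B\varphi$. By full faithfulness they come from Galois-invariant tensors on the dual of $T_pX$. These have reductive stabilizer by Theorem~\ref{thm:bk}(2), and their crystalline realizations are the $s_{i,x}$. A deformation with such tensors is $G_W$-adapted (\cite[Proposition 1.1.13]{Ki17}). The $G_W$-adapted deformations are those that come from lifts of $x$, and the \'etale tensors of a lift are the ones with crystalline realizations $s_{i,x}$ (\cite[Proposition 1.3.9]{Ki17}).
\end{proof}

\begin{theorem}\label{thm:hodge}
Let $f$ be a quasi-isogeny of type $\lambda$ between points $x,x' \in \cS(k)$.
\begin{enumerate}
\item Let $e \geq 2$. Then $(x,x',f)$ lifts to a quasi-isogeny of type $\lambda$ between points of $\cS(\cO)$ if and only if $\sigma\lambda = \lambda$.
\item Let $e<p-1$. Then every lift of $(x,x',f)$ to $\cO$ has type $\lambda$. In particular there is no lift if $\sigma\lambda \neq \lambda$.
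\end{enumerate}
\end{theorem}

\begin{proof}
The type of a quasi-isogeny between $\cO$-points is the type of an element of $G(\Qp)$, so it is fixed by $\sigma$.

Suppose that $e \geq 2$ and $\sigma\lambda = \lambda$. Let $\gamma \in G(L)$ be the matrix of $f$, and let $(B,B',\gamma)$ be the lift of $(b_x,b_{x'},\gamma)$ given by Theorem~\ref{thm:local}. Lemma~\ref{lem:kisin}(1) attaches lifts $\tilde x$ and $\tilde x'$ to $B$ and $B'$. Choose $n \geq 1$ such that $nf$ is an isogeny. The integral matrix $n\gamma$ defines a lift of $nf$ on $p$-divisible groups. By the Serre--Tate theorem and Grothendieck's existence theorem, $nf$ lifts to an isogeny $A_{\tilde x} \to A_{\tilde x'}$. Divide it by $n$. By Theorem~\ref{thm:bk}(2), the induced map on the duals of the rational Tate modules becomes $\gamma$ over $W(C)[1/p]$. So it respects the tensors and has type $\lambda$. This proves (1).

Now let $e<p-1$, and let $\tilde f$ be a lift of type $\lambda'$. By Lemma~\ref{lem:kisin}(2) it is given by some $\Gamma \in G(\fS[1/p])$. This element defines a $k[[u^{1/p^\infty}]]$-point of the Witt vector affine Grassmannian of $G$, with special point of type $\lambda$ and generic point of type $\lambda'$. By the closure relations for Schubert cells (\cite[Section 1.4]{Zhu}), $\lambda'-\lambda$ is a sum of positive coroots.

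Choose $n$ such that $n\tilde f$ is an isogeny. As $e<p-1$, homomorphisms of finite flat commutative $p$-group schemes over $\cO$ have flat kernels (\cite[Corollaire 3.3.6]{Ra}). So $\ker(n\tilde f)[p^i]$ has the same order in both fibers for all $i$. It follows that $\lambda$ and $\lambda'$ have the same weights on $\Lambda_W$, counted with multiplicity. The sum of the squares of these weights is a $W_0$-invariant positive definite quadratic form on $X_*$, and for this form
\[
    0 = |\lambda'|^2 - |\lambda|^2 = |\lambda'-\lambda|^2 + 2(\lambda'-\lambda,\lambda) \geq |\lambda'-\lambda|^2,
\]
because $\lambda$ is dominant. Thus $\lambda' = \lambda$.
\end{proof}

\subsection{A counterexample at Iwahori level}

An Iwahori level structure on a $p$-divisible group $X$ is a complete flag of finite flat subgroup schemes of $X[p]$. It defines a complete periodic lattice chain in the rational Dieudonn\'e module or Tate module. The analog of the type of a quasi-isogeny is the relative position of the two chains.

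\begin{construction}\label{con:flags}
Let $k$ be algebraically closed and fix $s \in k \setminus \Fp$. In this subsection we use covariant Dieudonn\'e modules, so that the Lie algebra attached to $M$ is $M/VM$. Let $X$ be the $p$-divisible group whose Dieudonn\'e module $M$ has basis $e_1,e_2,Ve_1,Ve_2$ with $Fe_i = Ve_i$. It has height $4$ and dimension $2$, and $FM = VM$ and $V^2M = pM$. Put $M' = V^{-1}M$ and $e_i' = V^{-1}e_i$, and define
\begin{align*}
    M_1 &= M + We_1', & M_3 &= M' + W\cdot V^{-1}(e_1'+e_2'),\\
    M_2 &= M + We_2', & M_4 &= M' + W\cdot V^{-1}(e_1'+[s]e_2').
\end{align*}
These lattices are stable under $F$ and $V$. They correspond to subgroup schemes
\begin{equation}\label{eq:diagram}
    0 \subset H_1,H_2 \subset H' \subset H_3,H_4 \subset X[p].
\end{equation}
We obtain two Iwahori level structures $(H_1,H',H_3)$ and $(H_2,H',H_4)$ on $X$. We regard the identity of $X$ as a quasi-isogeny between them.
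\end{construction}

\begin{theorem}\label{thm:iwahori}
Let $\cO$ be arbitrary. The quasi-isogeny from Construction~\ref{con:flags} has no lift to $\cO$ for which the chains of Tate modules have the same relative position as the chains of Dieudonn\'e modules.
\end{theorem}

\begin{proof}
Suppose that there is such a lift. The two chains of Dieudonn\'e modules share $M$ and $M'$, so the two chains of Tate modules share the corresponding members. By Tate's full faithfulness theorem the lifted quasi-isogeny is an isomorphism. It identifies the two subgroups of order $p^2$, since these are flat and agree on the generic fiber. We thus obtain a lift $\tilde X$ of $X$ together with a lift of the whole diagram \eqref{eq:diagram}. The Lie algebras of the quotients of $\tilde X$ by these subgroups are lattices
\[
    \fl \subset \fl_1,\fl_2 \subset \fl' \subset \fl_3,\fl_4 \subset p^{-1}\fl
\]
in the two-dimensional vector space $(\Lie\tilde X)[1/p]$. Each inclusion between neighbors has rank one modulo $\pi$, because the corresponding isogeny over $k$ has kernel $\alpha_p$.

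Consider the classes of these lattices in the Bruhat--Tits tree. The edges at a vertex $[\mathfrak a]$ correspond to the lines in $\mathfrak a/\pi$. Suppose that an inclusion $\mathfrak a \subset \mathfrak b$ has rank one modulo $\pi$. Then $[\mathfrak a] \neq [\mathfrak b]$. The path between them leaves $[\mathfrak a]$ along the kernel of $\mathfrak a/\pi \to \mathfrak b/\pi$, and it leaves $[\mathfrak b]$ along the image of this map.

We use the basis $e_1,e_2$ of $\fl/\pi = M/VM$ and the basis $e_1',e_2'$ of $\fl'/\pi = M'/M$, and we label lines by their slopes. We have $VM_i = VM + We_i$ for $i=1,2$. We also have $VM_4 = M + W(e_1'+[s]e_2')$ and
\[
    pV^{-1}(e_1'+[s]e_2') = F(e_1'+[s]e_2') = e_1 + [s^p]e_2,
\]
and the same formulas hold for $M_3$ with $s$ replaced by $1$. So the paths to $[\fl_1],\dots,[\fl_4]$ start in the directions
\[
    (0,\infty,1,s^p) \ \text{ at } [\fl], \qquad (0,\infty,1,s) \ \text{ at } [\fl'].
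\]
In both cases the four directions are distinct.

If $[\fl] \neq [\fl']$, then at least three of the four paths from $[\fl]$ do not start towards $[\fl']$. Their endpoints all lie in the same direction as seen from $[\fl']$, which is impossible. Hence $\fl'$ is a scalar multiple of $\fl$. This gives a linear isomorphism $\fl/\pi \to \fl'/\pi$ that carries $(0,\infty,1,s^p)$ to $(0,\infty,1,s)$. Therefore $s^p = s$, contrary to the choice of $s$.
\end{proof}

\end{document}
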